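# Additive quasi-isometries: a planar counterexample and a theorem for bounded tree-width

Claude

*Autonomous unpublished manuscript*

**Abstract.** Georgakopoulos asked whether every graph quasi-isometric to a planar graph is quasi-isometric to a planar graph with only additive error. We show that the answer is no. For every t there are N-vertex subcubic graphs, (1+o(1),1)-quasi-isometric to planar graphs, for which every map to a weighted K_t-minor-free graph has additive error Ω(log N). This disproves a conjecture of Nguyen, Scott and Seymour. We also prove another of their conjectures in a stronger form: a graph quasi-isometric to a graph of tree-width k is quasi-isometric, with only additive error, to a graph of tree-width bounded in terms of k alone.

## 1. Introduction

An *(L,A)-quasi-isometry* between connected graphs G and F is a map φ: V(G)→V(F) such that

d_F(φu,φv) ≤ L·d_G(u,v)+A and d_G(u,v) ≤ L·d_F(φu,φv)+A

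for all u,v, and every vertex of F is within distance A of the image. A map has *additive error at most A* if |d_F(φu,φv) − d_G(u,v)| ≤ A for all u,v. Graphs may be infinite.

When can L be reduced to 1 by changing the target? Nguyen, Scott and Seymour [14] record three problems.

* **The planar problem** (Georgakopoulos). For all L,A, is there A′ such that every graph (L,A)-quasi-isometric to a planar graph is (1,A′)-quasi-isometric to a planar graph?
* **The general conjecture** [14, 1.2]. This holds with planar graphs replaced by any class of connected graphs closed under contraction and subdivision.
* **The tree-width conjecture** [14, 1.6]. For all L,A there are A′,k such that every graph (L,A)-quasi-isometric to a graph of tree-width at most two is (1,A′)-quasi-isometric to a graph of tree-width at most k.

### Previous results

The multiplicative constant can be removed for the following targets:

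* trees (Chepoi, Dragan, Newman, Rabinovich and Vaxès [7]; Kerr [13]; see also [4]);
* graphs of bounded path-width (Nguyen, Scott and Seymour [14], who also announce the outerplanar case);
* cacti (Papasoglu and Swenson [15]);
* K_{2,t}-minor-free graphs (Chakraborty and Vaxès [6]).

Albrechtsen, Bonamy, Bourneuf and Davies [2] obtain additive quasi-isometries to targets that become forests after deleting few vertices. The general theorem of [6] requires bounded strong isometric path complexity, which already fails for tree-width two.

On the negative side, Davies, Hatzel and Hickingbotham [9] showed that reweighting the edges of a given target does not always suffice. Their targets have large girth and chromatic number, and their result leaves all three problems open. The planar problem is still listed as open in [11, 15].

### New results

We settle all three problems.

**Theorem 1.** For all integers t ≥ 5 and m ≥ 1 there is a connected graph G_{t,m} of maximum degree three, with O(t⁴·m·16^m) vertices, such that:

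1. Contracting a matching of G_{t,m} gives a planar graph, and the contraction map is a (1+1/(m+1), 1)-quasi-isometry.
2. If H is a graph with nonnegative real edge lengths and some map V(G_{t,m})→V(H) has additive error less than m/2, then H has a K_t minor.

So the planar problem has a negative answer, and the general conjecture is false. For fixed t the error is at least logarithmic in the number of vertices. Part 2 assumes no form of surjectivity.

**Theorem 2.** There is a function w with the following property. For all k,L,A there is A′ such that every graph (L,A)-quasi-isometric to a graph of tree-width at most k is (1,A′)-quasi-isometric to a graph of tree-width at most w(k).

The case k=2 proves the tree-width conjecture, with a width independent of L and A. Together the theorems give a dichotomy.

**Corollary 3.** For a minor-closed class 𝒞 of finite graphs, the following are equivalent.

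1. 𝒞 has bounded tree-width.
2. For all L,A there are t,A′ such that every graph (L,A)-quasi-isometric to a member of 𝒞 is (1,A′)-quasi-isometric to a K_t-minor-free graph.

### Method and credit

In Section 3.4 we use the idea of Albrechtsen, Diestel, Elm, Fluck, Jacobs, Knappe and Wollan [1]: view a quasi-isometry to F as a decomposition of G, modelled on F, into bags of small radius. For Theorem 2 we keep their bound on the radius but drop their bound on the spread. This lets us replace F by a graph with a tree-partition into small parts, to which geodesics of G still lift. The last step of Theorem 1 resembles their argument that long quasi-geodesic subdivisions force minors.

Splitting vertices to charge for turns comes from [9]. The two permutations in Section 2 are the classical bit-reversal nets. They are the ends of the large Bruhat hypercube of Ellenberg, Libedinsky, Plaza, Simental and Williamson [10], which suggested the construction. Reducing width by deleting a geodesic comes from [14]. The nested partitions in Section 3 are inspired by factorisation arguments on trees [5, 8]. The proofs of Theorems 1 and 2 are self-contained.

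## 2. The planar counterexample

Fix m and put n=2^m and M=m+1. Order Ω={0,1}^m lexicographically.

### 2.1 Two permutations

Define permutations α and β of Ω by

α(x)_j = 1 − x_{m+1−j} and β(x)_j = x_{m+1−j}.

A matrix D: Ω×Ω→ℝ is *Monge* if D(x,y)+D(x′,y′) ≤ D(x,y′)+D(x′,y) whenever x<x′ and y<y′.

**Lemma 2.1.** If D is Monge, then Σ_x D(x,βx) ≤ Σ_x D(x,αx).

*Proof.* Let π_j(x) agree with β(x) in the first j coordinates and with α(x) in the others. Thus π_0=α and π_m=β.

Fix j ≥ 1, and split Ω into pairs x<x′ that differ only in coordinate m+1−j. For each pair, y=π_{j−1}(x′) and y′=π_{j−1}(x) differ only in coordinate j, and y<y′. Also π_j(x)=y and π_j(x′)=y′. Summing the Monge inequalities over the pairs gives Σ D(x,π_j x) ≤ Σ D(x,π_{j−1}x). ∎

We now build a graph whose distances violate this inequality by nm.

### 2.2 The gadget

Let ξ,η: Ω→ℝ be small perturbations of the map x ↦ Σ x_i 10^{−i}. Both are increasing. If x and x′ first differ in coordinate i, then

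0.8·10^{−i} < |ξ(x)−ξ(x′)| < 1.2·10^{−i},  (1)

and likewise for η.

The *terminals* are the points p_x=(0,ξ(x)) and q_y=(1,η(y)) of the plane. The *chords* are the n straight line segments from p_x to q_{αx}. The 2n heights can be varied independently, so we may assume that no three chords share a point. The crossings cut the chords into at most n² *pieces*.

The *walls* are the following lines, counted with multiplicity:

* for each piece, one vertical line through its interior;
* for each x∈Ω, each a∈{0,…,m} and each sign, the line W^±_{x,a} through (0, ξ(x) ± δ10^{−a}) and (1, η(βx) ± δ10^{−(m−a)}).

Choose the vertical lines and δ∈[1/5,1/4] so that no wall contains a crossing of two chords. By (1), no wall contains a terminal. Let κ(x,y) be the number of walls separating p_x from q_y.

**Lemma 2.2.** Σ_x κ(x,αx) = Σ_x κ(x,βx).

*Proof.* We show that each wall contributes equally to both sums. A vertical wall contributes n to each.

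Consider a wall W^±_{z,a}. By (1), the side containing p_x depends only on the first a bits of x. The side containing q_y depends only on the first m−a bits of y. For both π=α and π=β, the map

x ↦ (first a bits of x, first m−a bits of πx)

is a bijection onto {0,1}^a×{0,1}^{m−a}. So the contributions are equal. ∎

Define a graph Γ as follows. Take disjoint copies of the chords, called *strands*. Replace each piece by a path whose length is M times the number of walls crossing that piece. This length is at least M. For each crossing of two chords, join its two copies by one edge, called a *switch*.

The graph Γ is connected, because the chord from p_{0…0} crosses all the others. Each terminal is a leaf at the end of a pendant path of length at least M. There are at most 3n² walls, so |V(Γ)|=O(m·8^m).

**Lemma 2.3.** For every x∈Ω,

d_Γ(p_x,q_{αx}) ≤ Mκ(x,αx) and d_Γ(p_x,q_{βx}) ≥ Mκ(x,βx)+m.

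*Proof.* The strand from p_x gives the first inequality.

Put y=βx, and let P be a path in Γ from p_x to q_y. It traces a curve in the plane. Its length is M times the number of wall crossings of this curve, plus the number of switches it uses. The curve crosses each of the κ(x,y) separating walls. If it meets another wall, we are done because M>m.

We may therefore assume that the curve stays strictly between W^−_{x,a} and W^+_{x,a} for every a. Define s_a∈(0,1) by s_a/(1−s_a)=10^{m−2a}. Say that a chord *passes test a* if, at abscissa s_a, it lies strictly between these two walls. The curve reaches every abscissa s_a. So for each a, the path P visits a strand whose chord passes test a.

We claim that each chord passes at most one test. It follows that P visits at least m+1 strands and uses at least m switches, as required.

Consider the chord from p_{x′} to q_{y′}, where y′=αx′. Put Δ=ξ(x′)−ξ(x) and Δ′=η(y′)−η(y). Passing test a means

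|(1−s_a)Δ+s_aΔ′| < δ((1−s_a)10^{−a}+s_a10^{a−m}).

Dividing by (1−s_a)10^{−a} gives

|10^aΔ+10^{m−a}Δ′| < 2δ ≤ 1/2.  (2)

Let i be the first coordinate where x and x′ differ, and j the first where y and y′ differ. Use the value m+1 if there is none. Then x and x′ agree in their first i−1 coordinates. By the definitions of α and β, they disagree in each of their last j−1 coordinates. Hence i+j ≤ m+2.

Put e=a−i and e′=m−a−j, so that e+e′ ≥ −2. Suppose e>e′. Then e ≥ 0, so i ≤ m. By (1), the left side of (2) is at least

0.8·10^e − 1.2·10^{e−1} ≥ 0.68,

a contradiction. The case e′>e is symmetric. So e=e′, that is, 2a=m+i−j. This determines a and proves the claim. ∎

**Corollary 2.4.** If |D(x,y)−d_Γ(p_x,q_y)| ≤ A for all x,y, where A<m/2, then D is not Monge.

*Proof.* By Lemmas 2.2 and 2.3, Σ D(x,βx) − Σ D(x,αx) ≥ nm−2nA > 0. Apply Lemma 2.1. ∎

### 2.3 Proof of Theorem 1

**Construction.** Let F_0 be a connected subcubic graph with O(t²) edges and a K_t minor, obtained by replacing each vertex of K_t by a path. Obtain F by subdividing every edge of F_0 twice. Draw F with straight edges in general position. There are O(t⁴) crossings.

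A *box* is a copy of Γ together with two *rails*. One is a path through the terminals p_x in order, and the other is a path through the terminals q_y in order. The ends of the rails are the four *corners*.

Replace a small neighbourhood of each crossing of F by a box. Attach the four loose ends to the corners in their cyclic order. Thus one of the two crossing edges is attached at the bottom left and top right, and the other at the top left and bottom right.

Call the rail edges and the remaining arcs of F *scaffold edges*. Replace each by a *scaffold path* of length Λ=|V(Γ)|+2M. The result is G=G_{t,m}. It is connected and subcubic, and has O(t⁴nΛ)=O(t⁴·m·16^m) vertices.

**Part 1.** Contracting the switches gives a planar graph. The contracted vertices are pairwise at distance at least M. So a path of length l in the planar graph lifts to a path of length at most l+l/M+1 between any chosen preimages of its ends. This proves part 1.

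**Part 2.** Let φ: V(G)→V(H) have additive error at most A<m/2. We may assume H is finite: keep one nearly shortest path between each pair of image vertices, and increase A slightly. Write d=d_G and D(u,v)=d_H(φu,φv).

By the choice of Λ, distances between terminals of one box are the same in G as in Γ. By Corollary 2.4, each box has x<x′ and y<y′ with

D(p_x,q_y)+D(p_{x′},q_{y′}) > D(p_x,q_{y′})+D(p_{x′},q_y).  (3)

Call the pairs p_xq_{y′} and p_{x′}q_y the *jumps* of that box. They give two disjoint routes through it:

* from the bottom left corner up the rail to p_x, by a jump to q_{y′}, and up to the top right corner;
* from the top left corner down the rail to p_{x′}, by a jump to q_y, and down to the bottom right corner.

These routes and the arcs of F form an abstract graph F*, whose edges are scaffold edges and jumps. It is a subdivision of F.

For each edge e of F*, define a connected subgraph R_e of H containing the images of its ends. For a jump, take a shortest path between these images. For a scaffold edge, take the union of shortest paths between the images of consecutive vertices of its scaffold path. In the second case, every vertex of R_e is within (1+A)/2 of the image of a vertex of that scaffold path.

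*Claim. If e and f have no common end, then R_e and R_f are disjoint.*

Suppose that they meet. There are four cases.

(a) *Both are jumps of the same box.* Exchanging the two shortest paths at a common vertex contradicts (3).

(b) *They are jumps pq and p′q′ of different boxes.* The same exchange gives D(p,p′)+D(q,q′) ≤ D(p,q)+D(p′,q′). Hence 2Λ ≤ 2|V(Γ)|+4A, which is false.

(c) *Both are scaffold edges.* Some vertices u,v of their scaffold paths have D(u,v) ≤ 1+A, so d(u,v) ≤ 1+2A < M. But no switch is incident with a scaffold path, so disjoint scaffold paths are at distance at least M.

(d) *e=pq is a jump and f is a scaffold edge.* Some u on the scaffold path of f has D(p,u)+D(u,q) ≤ D(p,q)+1+A. Hence

d(p,u)+d(u,q) ≤ d(p,q)+1+4A < d(p,q)+2M ≤ Λ.

A shortest p–q walk through u therefore does not use all the edges of any scaffold path. So it stays in the copy of Γ containing p and q, apart from excursions into scaffold paths that return to their starting terminal. Since it reaches u, it visits an end of f, which is a terminal other than p and q. It must then traverse the pendant path of that terminal twice. Its length is thus at least d(p,q)+2M, a contradiction.

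This proves the claim.

For v∈V(F_0), let B_v be the union of the R_e over the edges e of F* at v. Each edge uv of F_0 corresponds to a path of F* with at least three edges. Let B_{uv} be the union of the R_e over the edges of this path other than the first and last.

All these subgraphs are connected, and B_{uv} meets B_u and B_v. By the claim, all other pairs among them are disjoint. Choosing a B_u–B_v path in each B_{uv} gives an F_0 minor of H, and hence a K_t minor. ∎

## 3. Bounded tree-width

### 3.1 Straight sequences and lanes

Until Section 3.4, H is a graph and d is a finite, integer-valued pseudometric on V(H). We assume no relation between d and the edges of H. Walks may repeat a vertex consecutively.

We assume that H has a *tree-partition of width at most K*. This consists of a rooted tree T and disjoint, possibly empty, *parts* A_t (t∈T) of size at most K that cover V(H). Each edge lies within a part or joins the parts of adjacent nodes.

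Let H_s be the subgraph induced by the parts at s and its descendants. A *vertical path* in a rooted forest runs from a node down to a descendant, and may be trivial. The *top* of a subtree is its highest node.

We will partition rooted trees *from the top* as follows. A rule assigns to each node s a subtree with top s. Apply the rule at the root, then at every node outside the resulting subtree whose parent is inside it, and so on.

Fix c ≥ 0. The word **bounded** means bounded in terms of K and c only.

A sequence v_0,…,v_l is *C-straight* if

d(v_h,v_i)+d(v_i,v_j) ≤ d(v_h,v_j)+C for all h ≤ i ≤ j.

This property passes to subsequences and reversals. For z∈V(H) put

σ_z(u,v)=d(z,u)+d(u,v)−d(z,v) ≥ 0.

Then

σ_z(u,v)+σ_z(v,v′)−σ_z(u,v′) = d(u,v)+d(v,v′)−d(u,v′).  (4)

In particular, σ_z satisfies the triangle inequality.

**Lemma 3.1.**

(a) In a C-straight sequence starting at z, σ_z(u,v) ≤ C whenever u precedes v. Conversely, any sequence satisfying these inequalities for some z is 2C-straight.

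(b) In a C-straight sequence, replace any number of consecutive pairs a,b by C-straight sequences from a to b. The result is 14C-straight.

*Proof.* Part (a) follows from the definitions and (4).

For (b), let z be the first term. If u precedes v in the sequence replacing a,b, then (4) gives

σ_z(a,u)+σ_z(u,v)+σ_z(v,b) ≤ σ_z(a,b)+2C ≤ 3C.

So any u preceding v in the whole sequence satisfy σ_z(u,v) ≤ 3C+C+3C. Apply (a). ∎

A *lane system* over H is a rooted forest Y with a labelling λ: V(Y)→V(H) such that adjacent vertices have equal or adjacent labels.

* Its *load* is the maximum number of vertices with the same label.
* It is *C-straight* if the labels along every vertical path are C-straight. It is *straight* if this holds for a bounded C.
* A *hop* is the pair of labels of the ends of a vertical path, in either order.
* It *C-serves* (u,v) if there is a sequence u=u_0,…,u_h=v whose consecutive pairs are hops and which satisfies Σ_i (d(u_{i−1},u_i)+1) ≤ d(u,v)+C. This forces h ≤ C.
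* It *handles* a family of walks if, for one bounded C, it is C-straight and C-serves the pair of ends of every walk in the family.

Every hop is 1-served. The following is immediate from the definitions.

**Concatenation.** If u_0,…,u_j is c-straight and each consecutive pair is C-served, then (u_0,u_j) is j(C+c)-served.

**Lemma 3.2.** Let Y be a C-straight lane system of load at most ℓ, where C ≥ 1 is an integer. Form N by adding the vertices of H to Y as *hubs*, and joining each y∈V(Y) to the hub λy by an edge of length 2C. The edges xy of Y can be given nonnegative integer lengths, at most d(λx,λy)+C, so that:

(a) d_N(u,v) ≥ d(u,v) for all hubs u,v;

(b) d_N(u,v) ≤ d(u,v)+6C² whenever (u,v) is C-served.

Moreover:

(c) For each a∈V(H) there is a 36C²-straight lane system Z_a of load at most ℓ+1, consisting of one tree with root labelled a. It has a vertex labelled b whenever Y C-serves (a,b).

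*Proof.* For y in a tree of Y with root o, put p(y)=d(λo,λy). If x is an ancestor of y, then

d(λx,λy)−C ≤ p(y)−p(x) ≤ d(λx,λy).

Let τ(y) be the maximum of p on the path from o to y. Then p(y) ≤ τ(y) ≤ p(y)+C. Give each edge of Y the difference of the τ-values of its ends as its length. A vertical path from x to y now has length between d(λx,λy)−2C and d(λx,λy)+C.

Any path in Y consists of at most two vertical paths. So its length is at least the d-distance between its end labels minus 4C. Entering and leaving Y costs 4C, which proves (a). Each hop (u,v) is realised in N with length at most d(u,v)+5C, which proves (b).

For (c), label each hub by itself and take a shortest-path tree of N from a. Such a tree exists: give each reachable vertex its predecessor on a shortest path with fewest edges. Keep only the root paths to the hubs b for which (a,b) is C-served.

By (a), d(λx,λy) ≤ d_N(x,y)+4C for all x,y∈V(N). So if x precedes y on the root path to such a hub b, then

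d(a,λx)+d(λx,λy)+d(λy,b) ≤ d_N(a,b)+12C ≤ d(a,λy)+d(λy,b)+18C².

Thus σ_a(λx,λy) ≤ 18C², and Lemma 3.1(a) applies. ∎

Our goal is a lane system that handles all c-straight walks, with load depending only on K. We begin with walks that descend through T.

### 3.2 Threads

A *thread* is a path v_0…v_l of H with v_i∈A_{t_i}, where each t_i is a child of t_{i−1}. It *spans* the vertical path from t_0 to t_l. A lane system is *descending* if the labels along every vertical path form a thread.

**Lemma 3.3.** For each z∈V(H) there is a straight descending lane system Y_z of load at most W=(2K)^{K+1}, consisting of one tree with root labelled z. The last vertex of every c-straight thread starting at z occurs as a label.

*Proof.* Write σ=σ_z. Call a thread *tight* if σ(u,v) ≤ c whenever u precedes v on it. Subthreads of tight threads are tight, and so are c-straight threads starting at z.

Call a subtree S of T *ρ-rich* if it is a single node, or if every vertical path of S is spanned by ρ disjoint tight threads. Let S⁺ consist of S and the children of its nodes. Put C_{K+1}=c and C_ρ=2C_{ρ+1}+3ρc. We prove the following by downward induction on ρ=K+1,…,0.

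> Let S be ρ-rich with top s, and let a∈A_s. There is a descending tree with root labelled a, labels in the parts of S⁺, and load at most (2K)^{K+1−ρ}, such that:
>
> (i) σ(λx,λy) ≤ C_ρ whenever x is an ancestor of y;
>
> (ii) the last vertex of every tight thread from a within the parts of S⁺ occurs as a label.

The lemma follows from Lemma 3.1(a) by taking ρ=0, a=z, and S the full subtree at the node whose part contains z.

If S is a single node, take the star whose leaves are the ends of the tight one-edge threads from a. This covers ρ=K+1, since parts have size at most K.

Otherwise, partition S from the top into *blocks*. The block with top r consists of r and all its descendants t∈S such that the path from r to t is spanned by ρ+1 disjoint tight threads. Each block is a (ρ+1)-rich subtree.

For each block B with top r, and each b∈A_r that is the end of a tight thread from a, let Y_{B,b} be the tree given by induction. If r≠s, fix such a thread. Let B⁻ be the block containing the parent of r, and let b⁻ be the vertex of the thread at the top of B⁻. By (ii), Y_{B⁻,b⁻} has a vertex labelled b. Identify the root of Y_{B,b} with that vertex.

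This produces one descending tree. It satisfies (ii), as we see by restricting a tight thread to its portion starting at the last block top it visits. Each node of T lies in B⁺ for at most two blocks B, and each block has at most K trees. This gives the load bound.

To prove (i), consider a root path. Let a=b_0,b_1,…,b_l be the labels of the roots of the successive trees it uses, where b_i∈A_{r_i}. By construction there is a tight thread Q_i from b_{i−1} to b_i.

Choose disjoint tight threads P_1,…,P_ρ spanning the path from r_0 to r_l. Each Q_i meets one of them, since otherwise r_i would belong to the block of r_{i−1}. In particular, l=0 if ρ=0. Choose a vertex u_i of Q_i on one of the P's. Then

* σ(u_i,u_{i+1}) ≤ 2c, by passing through b_i;
* σ(u_i,u_j) ≤ c if i ≤ j and both lie on the same P.

Given i<j, traverse u_{i+1},…,u_j as follows. Jump to the last term on the same P as the current term, step to the next term, and repeat. Each P is used at most once, so

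σ(b_i,b_j) ≤ c+ρc+2(ρ−1)c+c = 3ρc.

For an arbitrary ordered pair on the root path, we add at most C_{ρ+1} at each end. This proves (i). ∎

**Lemma 3.4.** There is a function g such that some descending lane system of load at most g(K) handles all c-straight threads.

*Proof.* We use induction on K, with g(0)=0.

Partition T from the top into *regions*. The region with top s consists of s and all t such that some Y_z with z∈A_s has a label in A_t. By Lemma 3.3, a c-straight thread starting in the top part of a region stays in that region. Hence every c-straight thread meets at most two regions.

Let Y be the disjoint union of the Y_z, over all z in top parts of regions. Its load is at most KW. For each nonempty part, between 1 and K²W vertices of Y have their label in that part.

Define a graph H′ as follows. Its vertices are the pairs (y,v), where y∈V(Y) and v≠λy lies in the same part as λy. Join (y,v) to (y′,v′) if y′ is a child of y and vv′∈E(H). Pull back d along (y,v)↦v.

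Each tree of Y indexes a tree-partition of width at most K−1 of the corresponding subgraph of H′. Apply induction to each, and forget the first coordinates of the labels. This gives a descending lane system over H of load at most K²W·g(K−1).

Add Y to this system. Also add, for each v∈V(H), a star rooted at v whose leaves are its neighbours in child parts. The total load is at most

g(K) := K²W·g(K−1)+KW+K+1.

Let Q be a c-straight thread within one region, ending in A_t. Choose y∈V(Y) with label in A_t, and let P be the thread of labels on its root path. Then P meets every part that Q meets. A subthread of Q that avoids P lifts, along this root path, to a c-straight thread of H′. Its ends are therefore served.

If Q meets P, its first and last vertices on P form a hop. So Q splits into at most one hop, two edges and two subthreads avoiding P. An arbitrary c-straight thread consists of at most two such threads Q and one edge. Concatenation completes the proof. ∎

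### 3.3 All straight walks

**Proposition 3.5.** There is a function f such that some lane system of load at most f(K) handles all c-straight walks in H.

*Proof.* We use induction on K, with f(0)=0.

Partition T from the top into regions by a new rule. Given a top s, consider all ordered pairs a,b∈A_s, including a=b, that are joined by a c-straight walk in H_s. For each, choose a c-straight a–b path R(a,b) in H_s. One exists because erasing loops gives a subsequence. The region S consists of s and all nodes whose parts meet one of these at most K² *chosen paths*.

Form H⁺ from H by adding *virtual edges*. Let s′ be the top of a region and t its parent. Join distinct nonadjacent a,b∈A_t if some c-straight a–b walk in H has all its interior terms in H_{s′}.

For a region S with top s, let J_S be the subgraph of H⁺ induced by the parts of S. An excursion from these parts into a subtree below S leaves from and returns to the same part. Hence:

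(∗) If a c-straight walk in H_s has both ends in J_S, then deleting its terms outside J_S leaves a c-straight walk in J_S.

We first construct a lane system over H⁺ and then remove the virtual edges.

**Step 1: inside a region.** Let X be the vertex set of the union of the chosen paths of S. It meets every nonempty part of S. So J_S−X has a tree-partition of width at most K−1. Take the lane system given by induction for J_S−X.

Add a copy of each chosen path, rooted at one end. For each vertex v of J_S, add a star rooted at v whose leaves are its neighbours in J_S that lie in the same part or in child parts. The resulting system Y_S has load at most

ℓ := f(K−1)+K²+2K.

Follow any c-straight walk in J_S. On reaching a chosen path, hop to the last visit of the walk to that path, take the next step of the walk, and continue. This splits the walk into at most K² hops, 2K² edges and K²+1 walks in J_S−X. By concatenation, Y_S handles all c-straight walks in J_S.

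For a∈A_s, let Z_a be the tree over J_S obtained from Y_S by Lemma 3.2(c).

**Step 2: between regions.** Contract each region of T to a node, and assign to it its top part. Define a graph H* on these parts as follows. Let S have top s, and let s′ be the top of a child region. Join a∈A_s to a′∈A_{s′} if some c-straight a–a′ walk in H⁺ has all its terms but the last in J_S. Fix one such walk for each edge.

Lemma 3.4 gives a descending lane system Y* over H*, of load at most g(K), that handles its c-straight threads. We expand Y* to a lane system over H⁺.

For each y∈V(Y*) with label a, take a separate copy of Z_a. For each child y′ of y, with label a′, let b be the penultimate term of the fixed a–a′ walk. The copy of Z_a has a vertex labelled b. Make the root of the copy for y′ a child of that vertex. Finally, keep only the roots of the copies and their ancestors.

The sequence a,b,a′ is c-straight. So two applications of Lemma 3.1(b) show that the expanded system is straight. It retains every hop of Y*. Each region receives at most K·g(K) copies, so its load is at most K·g(K)(ℓ+1).

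Let Y⁺ be the disjoint union of this system and all the Y_S. Its load is at most

ℓ′ := ℓ+K·g(K)(ℓ+1).

**Step 3: Y⁺ handles the c-straight walks of H.** Such a walk has a unique highest region S_0, with top s_0, and it lies in H_{s_0}. Split it at a term in J_{S_0}. By reversal and concatenation, it suffices to treat a c-straight walk Q in H_{s_0} from a vertex a_0 of J_{S_0} to some vertex v.

Let S_0,…,S_l be the regions leading down to the one containing v, with tops s_0,…,s_l. If l=0, use (∗) and Step 1.

Otherwise, for 1 ≤ i ≤ l, let b_{i−1} be the last term of Q outside H_{s_i}, and let a_i be the next term. Then b_{i−1} lies in J_{S_{i−1}} and a_i∈A_{s_i}. From a_i onwards, Q stays in H_{s_i}.

By (∗), the sequence a_1,…,a_l is a c-straight thread of H*. So (a_1,a_l) is served by Step 2. The pair (a_l,v) is served by (∗) and Step 1, and so is (a_0,b_0).

It remains to serve the edge b_0a_1. For this, add to Y⁺ a star at every vertex of H, whose leaves are its neighbours in child parts. The load is now at most ℓ″ := ℓ′+K+1. Concatenation along a_0,b_0,a_1,a_l,v finishes this step.

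**Step 4: removing virtual edges.** For each virtual edge ab, fix a top s′ and a walk witnessing it. The second and penultimate terms a′,b′ of this walk lie in A_{s′}, and the chosen path R(a′,b′) exists. The sequence a,a′,b′,b is c-straight. So the walk a,R(a′,b′),b in H is 14c-straight.

Subdivide each edge of Y⁺ whose labels form a virtual edge, and label it along this walk. The result is a lane system over H. It retains all hops and is straight by Lemma 3.1(b).

Consider a vertex v in the region with top s′, and let t be the parent of s′. A new vertex labelled v can only come from an edge of Y⁺ with both labels in A_t. Since Y⁺ is a forest, there are at most Kℓ″ such edges. Each contributes at most one copy of v. So the final load is at most f(K) := (K+1)ℓ″. ∎

### 3.4 Proof of Theorem 2

Let φ be an (L,A)-quasi-isometry from G to a graph F of tree-width at most k.

**A graph-decomposition.** Following the viewpoint of [1], give each h∈V(F) the bag

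V_h={v∈V(G) : d_F(φv,h) ≤ L+A}.

Put r=⌈L(2L+2A+1)+A⌉. The bags have three properties:

* (D1) Every vertex and every edge of G lies in a bag.
* (D2) For each v∈V(G), the nodes whose bags contain v induce a connected subgraph.
* (D3) All bags are nonempty, and vertices in equal or adjacent bags are at distance at most r in G.

Here (D2) holds because these nodes form a ball in F.

Take a tree-decomposition (T,(B_t)) of F with bags of size at most K=k+1. Let H have vertices (t,h) with h∈B_t. Join (t,h) to (t,h′) if hh′∈E(F), and to (t′,h) if tt′∈E(T). Then H has a tree-partition of width at most K.

Give (t,h) the bag V_h. Each vertex of F has been replaced by a connected subgraph, and each edge of F is represented. So (D1)–(D3) hold for H as well, although H need not be quasi-isometric to G.

**Lifting geodesics.** For each x∈V(H), choose a vertex ψx in its bag. Put d(x,y)=d_G(ψx,ψy). We claim that any x,y∈V(H) are joined by a 6r-straight walk.

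Let v_0…v_l be a shortest path in G from ψx to ψy. Put x_0=x and x_{l+1}=y. For 1 ≤ i ≤ l, choose a node x_i whose bag contains v_{i−1} and v_i. By (D2), we can join x_i to x_{i+1} through nodes whose bags contain v_i. By (D3), ψ maps these nodes to within r of v_i. So the concatenated walk is 6r-straight.

**The new target.** Apply Proposition 3.5 with c=6r, and then Lemma 3.2. We obtain a weighted graph N and an integer C, depending only on k and r, such that

d(x,y) ≤ d_N(x,y) ≤ d(x,y)+6C² for all hubs x,y.

By (D3), the edge lengths of N are integers between 0 and r+2C. Grouping the vertices of N by the parts containing their labels gives a tree-partition of width at most K(f(K)+1). Taking the union of each part with its parent part shows that N has tree-width at most

w(k) := 2K(f(K)+1)−1.

Replace every edge of positive length by a path of that length, and contract the edges of length zero. The resulting unweighted graph G′ has the same distances between hubs, and has tree-width at most w(k).

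Map each v∈V(G) to a hub whose bag contains v. This map has additive error at most 2r+6C². Every vertex of G′ is within r+4C of a hub. Every hub x is within r+6C² of the image of ψx. So the map is a (1,A′)-quasi-isometry with A′=2r+4C+6C². ∎

Disconnected graphs, as allowed in [14], are treated one component at a time.

## 4. Consequences

**Proof of Corollary 3.** Theorem 2 gives 1⇒2, since a graph of tree-width at most w has no K_{w+2} minor. If 𝒞 has unbounded tree-width, it contains every finite planar graph by the grid theorem [16]. Theorem 1 then shows that statement 2 fails for (L,A)=(2,1). ∎

The counterexample can also be a single graph.

**Corollary 4.** There is a countable connected subcubic graph G_∞ that is (2,1)-quasi-isometric to a planar graph, but has no map of finite additive error to any weighted graph that excludes a finite minor.

*Proof.* Join the graphs G_{m,m}, for m ≥ 5, in a chain by bridges whose ends are distinct interior vertices of scaffold paths. Contracting the switches gives a planar graph. Each G_{m,m} is an isometric subgraph, so Theorem 1 forces every finite clique minor in the target. ∎

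Georgakopoulos and Papasoglu [12] asked for which finite graphs X excluding a fat X minor implies a map of bounded additive error onto an X-minor-free graph; see also [6]. A minor model is *2-fat* if its branch sets and branch paths are pairwise at distance at least 2, except for incident vertex–edge pairs.

**Corollary 5.** This implication fails for every non-planar X, including K_5 and K_{3,3}.

*Proof.* Sets at distance at least 2 remain disjoint when a matching is contracted. So a 2-fat X minor in G_{t,m} or G_∞ would give an X minor in a planar graph. Now apply Theorem 1 with t=|V(X)|, or Corollary 4. ∎

Theorem 2 does not say that the tree-width can be preserved exactly. Whether one can take w(k)=k remains open, even for k=2.
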